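# A Segre–Manin theorem for algebraic tori, and a counterexample to Voskresenskiĭ's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a birational rigidity theorem for algebraic tori of any dimension, over non-closed fields and for finite group actions. It has three consequences. First, there are stably rational tori that are not rational, for instance over $\mathbb Q$. This disproves Voskresenskiĭ's conjecture. Second, there are complex Fano varieties that are stably rational and birationally solid. Third, the conjecture of Cheltsov, Dubouloz and Kishimoto on $G$-solid toric Fano varieties holds in every dimension.

## 1. Introduction

The Segre–Manin theorem says that a smooth cubic surface of Picard rank one over a perfect field is birationally rigid, and hence irrational. Cheltsov, Krylov and Ma'u [CKM] recently found its equivariant analogue for cubic threefolds. As they recall, equivariant birational rigidity grew out of irrationality problems over non-closed fields. The method can prove irrationality even when every stable invariant vanishes. We develop it for tori of arbitrary dimension and apply it to a problem of this kind.

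### Stably rational tori

A $k$-variety $X$ is *stably rational* if $X\times\mathbb P^n$ is $k$-rational for some $n$. Stable rationality of a torus can be read off from its character lattice. Voskresenskiĭ conjectured that **every stably rational torus is rational** ([Vo2, p. 68]; see also [FvG]).

The known results all support the conjecture.

- Tori of dimension 2 are rational (Voskresenskiĭ [Vo1]).
- The conjecture holds in dimension 3 (Kunyavskiĭ [Ku]).
- Hoshi and Yamasaki [HY] classified the stably rational tori of dimensions 4 and 5. Lemire [Le] proved that those of dimension 4 are rational, with ten possible exceptions.
- Klyachko [Kl] proved rationality for an infinite class of stably rational tori; see also [FvG].

We show that the conjecture is false. Write $\mathsf Q_{2d}$ for the generalized quaternion group of order $2d$.

**Theorem A.** *Let $d=2^r$ with $r\ge 22$. Let $L/k$ be a Galois extension with group $\mathsf Q_{2d}$, in any characteristic. There is a $k$-torus $T$ of dimension $d$, split by $L$, with the following properties.*

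1. *$T\times\mathbb P^d$ and $T\times T$ are $k$-rational.*
2. *$T$ is not $k$-rational. It is not even $k$-birational to $Z\times\mathbb P^1$ for any $k$-variety $Z$.*
3. *Every birational self-map of $T$ over $k$ is a group automorphism followed by a translation.*

*There are at least $d^{d/4}$ such tori, no two of which are $k$-birational.*

Such an extension $L/k$ exists over every global field by Shafarevich's theorem [NSW, Theorem 9.6.1], and hence over every infinite finitely generated field. It also exists over $\mathbb C(t)$.

### Complex varieties

Stably rational irrational complex threefolds were constructed in [BCSS]. Tschinkel and Zhang [TZ] found smooth cubic threefolds with this property. Gong and Xu [GX] showed that their products with $\mathbb P^1$ are still irrational. All these varieties are birational to conic bundles.

A Fano variety is *birationally solid* if it is not birational to any Mori fibre space with positive-dimensional base. To our knowledge, no stably rational complex example of dimension greater than one was known.

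**Theorem B.** *Let $d=2^r$ with $r\ge22$. There is a complex $\mathbb Q$-factorial terminal Fano variety $X$ of dimension $d$ and Picard rank one such that $X\times\mathbb P^d$ is rational and $X$ is birationally solid. More strongly, $X$ has no dominant rational map with positive-dimensional base and uniruled general fibre.*

### Finite group actions

Let $X$ be a terminal toric Fano variety with torus $T$ and character lattice $M$. Suppose that $X$ is minimal for a group $T\rtimes W$, with $W\subset \mathrm{GL}(M)$ finite. Cheltsov, Dubouloz and Kishimoto showed that $X$ is $(T\rtimes W)$-solid if and only if $M_{\mathbb Q}$ is an irreducible $W$-module [CDK, §3]. They conjectured that $X$ is then $G$-solid for every sufficiently large finite subgroup $G\subset T\rtimes W$ mapping onto $W$ [CDK, Conjecture 1.5]. They proved this in dimension at most 3. Stor [St] has since studied $(\mathbb P^1)^3$ in detail. The following theorem proves the conjecture in general.

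**Theorem C.** *Let $T$ be a complex algebraic torus of dimension $d\ge2$. Let $G\subset \mathrm{Aut}(T)=T\rtimes\mathrm{GL}(M)$ be a finite group that acts irreducibly on $M_{\mathbb Q}$. Suppose that*
$$|G\cap T|>\big(2(d+1)\sqrt d\,\big)^d .$$
*Then every $G$-Mori fibre space that is $G$-birational to $T$ has a point as its base and is a toric Fano compactification of $T$. Every birational self-map of $T$ that normalizes $G$ lies in $\mathrm{Aut}(T)$.*

### Method and scope

All three results come from one rigidity theorem, Theorem 2.1. Its proof follows the Noether–Fano method. As in [CKM, §5], we deduce that a linear system is canonical from the log canonicity of its double.

The main new ingredient is Lemma 3.1. It bounds all singularities of a Laurent polynomial by the length of the longest segment of rational direction in its Newton polytope. Its proof applies the Frobenius argument of Hara and Watanabe [HW] to the standard splitting of a torus.

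The lattices in Theorem A are stably free modules over a quaternion order. Non-free modules of this kind were discovered by Swan [Sw]. The use of the mass formula to study them goes back to Vignéras [Vi]; see also [SV].

The lattices are found by counting, and we have not tried to minimize $d$. Our examples do not settle the conjecture for tori with a cyclic splitting field, and in particular over finite fields.

## 2. The rigidity theorem

Let $\mathbb K$ be an algebraically closed field. Let $M$ be a lattice of rank $d\ge2$ with dual $N$, and let $T=\operatorname{Spec}\mathbb K[M]$. We write $x^m$ for the monomial with exponent $m\in M$.

Let $\Gamma$ be a group of ring automorphisms of $\mathbb K[M]$ that preserves $\mathbb K$, not necessarily pointwise, and has finite orbits on $\mathbb K(T)$. Since $M=\mathbb K[M]^\times/\mathbb K^\times$, the group $\Gamma$ acts on $M$ through a finite group $W\subset\mathrm{GL}(M)$.

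Fix a finite normal subgroup $\Delta\subset\Gamma$ consisting of translations by points of $T(\mathbb K)$. Let $M_\Delta\subset M$ be the sublattice of characters trivial on $\Delta$. It is $W$-stable, and its index $|\Delta|$ is invertible in $\mathbb K$.

We use two cases.

- **Arithmetic case.** $T$ comes from a torus over a field $k$, $\mathbb K=\bar k$, $\Gamma=\mathrm{Aut}(\bar k/k)$ and $\Delta=1$.
- **Geometric case.** $\Gamma$ is a finite subgroup of $\mathrm{Aut}(T)$, and $\Delta=\Gamma\cap T$.

Define
$$
\sigma=\min_{\substack{0\ne m\in M_\Delta\\ 0\ne v\in N}}\ \max_{g\in W}\ |\langle gm,v\rangle|,
\qquad
\kappa=\begin{cases}2&\text{if } -1\in W,\\ d+1&\text{otherwise.}\end{cases}
$$
We call the action **sparse** if $\sigma>2\kappa$. When $-1\in W$, this means $\sigma\ge5$.

**Theorem 2.1.** *Suppose that the action of $\Gamma$ on $T$ is sparse.*

*(a) Let $Y$ be a smooth variety with function field $\mathbb K(T)$. Let $\pi\colon Y\to Z$ be a dominant morphism such that $\dim Z>0$ and $\mathbb K(Z)$ is $\Gamma$-stable. Then $\pi^{-1}(Z^\circ)$ carries a nonzero regular pluricanonical form, for some dense open $Z^\circ\subset Z$.*

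*(b) Every $\Gamma$-equivariant birational map from $T$ to a torus with a sparse $\Gamma$-action is an isomorphism.*

*(c) Suppose that $\operatorname{char}\mathbb K=0$. Let $Y$ be a terminal Fano variety with function field $\mathbb K(T)$ on which $\Gamma$ acts regularly. Then $Y$ is a toric compactification of $T$.*

We record some elementary consequences of sparseness. Since $\sigma>0$, the $W$-modules $M_{\mathbb Q}$ and $N_{\mathbb Q}$ are irreducible. Since $d\geq 2$, there are no nonzero fixed vectors in $M_{\mathbb R}$ or $N_{\mathbb R}$.

Hence a $W$-stable rational polytope $P_0\subset M_{\mathbb R}$ with more than one point has dimension $d$ and centroid $0$. It satisfies
$$-P_0\subset(\kappa-1)P_0. \tag{2.1}$$
This is clear if $-1\in W$. Otherwise it is the classical inclusion $-P_0\subset dP_0$ for a convex body with centroid $0$ [BF, §34].

## 3. Orders of vanishing of Laurent polynomials

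No group acts in this section. Choose a basis of $M$, with corresponding monomials $x_1,\dots,x_d$, and put
$$\omega=\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_d}{x_d}.$$
Up to sign, $\omega$ does not depend on the basis.

A *divisor over $T$* is a prime divisor $E$ on a normal variety with function field $\mathbb K(T)$. We identify two such divisors if they define the same valuation $\operatorname{ord}_E$. Define $A(E)\in\mathbb Z$ and $v_E\in N$ by
$$A(E)=1+\operatorname{ord}_E\omega,\qquad \langle m,v_E\rangle=\operatorname{ord}_E x^m .$$

We use three standard facts, valid in every characteristic.

- A wedge product of logarithmic differentials has at most a simple pole along $E$. In particular $A(E)\ge0$.
- If $v_E=0$, then $E$ has a centre on the smooth variety $T$. In this case $A(E)=1$ if $E$ is a prime divisor of $T$, and $A(E)\ge2$ otherwise.
- For primitive $v\in N$ there is a toric divisor $E_v$ with $\operatorname{ord}_{E_v}f=\min_{m\in\operatorname{supp}f}\langle m,v\rangle$ for all nonzero $f\in\mathbb K[M]$. It has $A(E_v)=0$.

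**Lemma 3.1.** *Let $M'\subset M$ be a sublattice whose index is finite and invertible in $\mathbb K$. Let $P\subset M_{\mathbb R}$ be a polytope, and let $\ell>0$ be such that*
$$tm\notin P-P\qquad\text{for all real } t>\ell\text{ and all } 0\ne m\in M'.$$
*Let $0\neq f\in\mathbb K[M]$ have support contained in $P$ and in a single coset of $M'$. Then every divisor $E$ over $T$ satisfies*
$$0\le \operatorname{ord}_Ef-\min_{m\in\operatorname{supp}f}\langle m,v_E\rangle\le \ell\,A(E).$$

*Proof.* The first inequality holds for any valuation. We prove the second.

*Step 1: the Cartier operator.* Suppose that $\operatorname{char}\mathbb K=p>0$. Let $t_1,\dots,t_d\in\mathbb K(T)$ be such that
$$\omega_t=\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_d}{t_d}\neq0 .$$
Every rational $d$-form can be written uniquely as
$$\eta=\sum_{0\le i_1,\dots,i_d<p}u_i^p\,t_1^{i_1}\cdots t_d^{i_d}\ \omega_t,\qquad u_i\in\mathbb K(T).$$
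The Cartier operator is given by $\mathcal C(\eta)=u_0\,\omega_t$. It is additive and does not depend on the choice of $t_1,\dots,t_d$; see [BK, §1.3]. We compute it in two coordinate systems.

First take $t_i=x_i$. For $q=p^e$ and $c\in\mathbb K$ we get
$$\mathcal C^e(cx^m\omega)=\begin{cases}c^{1/q}x^{m/q}\omega&\text{if } m\in qM,\\0&\text{otherwise.}\end{cases}\tag{3.1}$$

Next take for $t_1$ a uniformizer at $E$. Take for $t_2,\dots,t_d$ units at $E$ whose residues form a separating transcendence basis of $\mathbb K(E)$. Then $\operatorname{ord}_E\omega_t=-1$. The residues of the monomials $t_2^{i_2}\cdots t_d^{i_d}$ with exponents less than $p$ are linearly independent over $\mathbb K(E)^p$. So the terms of lowest order in $\eta$ cannot cancel, and
$$1+\operatorname{ord}_E\eta=\min_i\,(p\operatorname{ord}_Eu_i+i_1)\le p\operatorname{ord}_Eu_0=p\,\big(1+\operatorname{ord}_E\mathcal C(\eta)\big).$$
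Iterating gives
$$1+\operatorname{ord}_E\eta\le q\,\big(1+\operatorname{ord}_E\mathcal C^e(\eta)\big).\tag{3.2}$$

*Step 2: the bound in characteristic $p$.* Let $q=p^e$ be large, and let $a$ be the largest integer with $a<q/\ell$. The support of $f^a$ lies in $aP$ and in one coset of $M'$.

No two distinct points of this support are congruent modulo $qM$. Indeed, their difference would lie in $qM\cap M'=qM'$. Then $(q/a)m\in P-P$ for some nonzero $m\in M'$, although $q/a>\ell$.

Let $m_0$ be a vertex of the Newton polytope of $f$ at which $v_E$ is minimal. Since $m_0$ is a vertex, $am_0\in\operatorname{supp}f^a$. By (3.1), exactly one term of $x^{-am_0}f^a\omega$ survives under $\mathcal C^e$, so
$$\mathcal C^e\big(x^{-am_0}f^a\omega\big)=c\,\omega\qquad\text{for some } c\in\mathbb K^\times.$$
Now (3.2) gives
$$A(E)+a\big(\operatorname{ord}_Ef-\langle m_0,v_E\rangle\big)\le q\,A(E).$$
Divide by $a$ and let $q\to\infty$. Since $q/a\to\ell$, the bound follows.

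*Step 3: characteristic zero.* Choose a smooth affine variety $U$ on which $E$ is a smooth prime divisor $\{t=0\}$. After shrinking $U$, we may assume that:

- $U\setminus E\to T$ is an open immersion;
- each of $x_1,\dots,x_d,f$ is a power of $t$ times a unit on $U$;
- $\omega$ is a power of $t$ times a nowhere vanishing regular $d$-form on $U$.

Spread these data out over a finitely generated subring of $\mathbb K$ in which $[M:M']$ and the nonzero coefficients of $f$ are invertible. The geometric fibre over a general closed point has positive characteristic and retains all the listed properties. The support of $f$ and the values $A(E)$, $v_E$, $\operatorname{ord}_Ef$ are unchanged. So Step 2 applies. ∎

Every $f$ satisfies the hypotheses with $M'=M$ and some $\ell$. Therefore
$$A(E)=0\ \Longrightarrow\ E=E_{v_E}.\tag{3.3}$$

## 4. The Noether–Fano argument

Until the proof of Theorem C, we assume that the action of $\Gamma$ is sparse.

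An *invariant system* is a $\Gamma$-stable $\mathbb K$-subspace $V\subset\mathbb K(T)$ with $2\le\dim V<\infty$. Put $\operatorname{ord}_EV=\min_{0\ne f\in V}\operatorname{ord}_Ef$.

An *adjoint divisor of slope $c\in\mathbb Q$* for $V$ is a function on the set of divisors over $T$ of the form
$$D(E)=\operatorname{ord}_E\omega-c\operatorname{ord}_EV+\tfrac1n\operatorname{ord}_Eu,\qquad u\in\mathbb K(T)^\times,\ n\ge1.\tag{4.1}$$
It is *effective* if $D(E)\ge0$ for all $E$. On a projective model $Y$ it gives a $\mathbb Q$-divisor in the class $K_Y+c\mathcal M_Y$, where $\mathcal M_Y$ is the mobile linear system defined by $V$.

The set of adjoint divisors of slope $c$ does not change if we multiply $\omega$ or $V$ by a nonzero rational function. In particular it depends only on $V$ and the field $\mathbb K(T)$, and not on the torus.

**Proposition 4.1.** *Let $V$ be an invariant system. The slopes of its effective adjoint divisors have a minimum, and exactly one effective adjoint divisor $D_V$ has that slope. Moreover:*

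1. *$D_V(E)+1\ge A(E)/2$ for all $E$.*
2. *There is a nonempty finite $W$-stable set $S\subset N$ of primitive vectors such that $D_V$ vanishes exactly on the prime divisors of $T$ and on the $E_v$ with $v\in S$.*

*Proof. Step 1: the Newton polytope.* The ring $\mathbb K[M]$ is factorial. So we can choose $\varphi\in\mathbb K(T)^\times$ such that $V_0=\varphi V$ lies in $\mathbb K[M]$ and its elements have no common factor. For $\gamma\in\Gamma$, the space $\gamma V_0=(\gamma\varphi/\varphi)V_0$ has the same two properties. Hence $\gamma\varphi/\varphi$ is a unit, and $\gamma V_0=x^{m_\gamma}V_0$ for some $m_\gamma\in M$.

Let $P$ be the convex hull of the supports of the elements of $V_0$, and let $b\in M_{\mathbb Q}$ be its centroid. Then $\gamma P=P+m_\gamma$, so $P-b$ is $W$-stable. It has more than one point because $\dim V\ge2$, and so it has dimension $d$. Define
$$h(v)=\langle b,v\rangle-\min_{m\in P}\langle m,v\rangle,\qquad \mu=\min_{0\ne v\in N}h(v),\qquad S=\{v\in N: h(v)=\mu\}.$$
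Since $b$ is an interior point of $P$, the minimum $\mu$ is attained and is a positive rational number. The set $S$ is finite and $W$-stable, and it consists of primitive vectors. By irreducibility, $S$ spans $N_{\mathbb Q}$ and $\sum_{v\in S}v=0$.

*Step 2: applying Lemma 3.1.* Suppose that $tm\in P-P$ with $t>0$ and $0\ne m\in M_\Delta$. Take $v\in S$. The set $P-P$ is $W$-stable, so (2.1) gives
$$t\sigma\le t\max_{g\in W}|\langle gm,v\rangle|\le h(v)+h(-v)\le\kappa\mu .$$
Thus $P$ satisfies the hypothesis of Lemma 3.1 with $M'=M_\Delta$ and $\ell=\kappa\mu/\sigma$.

For $\gamma\in\Delta$ we have $\gamma P=P$, so $m_\gamma=0$. Hence $V_0$ has a basis of $\Delta$-eigenvectors, and each of them has support in one coset of $M_\Delta$. Given $E$, choose a basis vector whose support contains a point of $P$ at which $v_E$ is minimal. Lemma 3.1, applied to this vector, gives
$$\operatorname{ord}_EV_0\le\langle b,v_E\rangle-h(v_E)+\frac{\kappa\mu}{\sigma}A(E).\tag{4.2}$$

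*Step 3: existence.* Put
$$D_V(E)=A(E)-1+\frac{\langle b,v_E\rangle-\operatorname{ord}_EV_0}{\mu}.$$
This is an adjoint divisor of slope $1/\mu$. By (4.2),
$$D_V(E)\ge\Big(1-\frac\kappa\sigma\Big)A(E)-1+\frac{h(v_E)}\mu,\qquad\text{where } 1-\frac\kappa\sigma>\frac12.\tag{4.3}$$
This proves (1). We now distinguish three cases.

- Suppose that $v_E\ne0$. Then $h(v_E)\ge\mu$, so $D_V(E)\ge0$. Equality forces $A(E)=0$ and $v_E\in S$, and then $E=E_{v_E}$ by (3.3). Conversely, $D_V(E_v)=-1+h(v)/\mu=0$ for $v\in S$.
- Suppose that $v_E=0$ and $E$ is not a divisor of $T$. Then $A(E)\ge2$, so $D_V(E)>0$ by (4.3).
- Suppose that $E$ is a divisor of $T$. Then $A(E)=1$, $v_E=0$ and $\operatorname{ord}_EV_0=0$, so $D_V(E)=0$.

Thus $D_V$ is effective and (2) holds.

*Step 4: minimality and uniqueness.* Let $D$ be an effective adjoint divisor of slope $c$. We can write
$$D(E)=A(E)-1+c\big(\langle b,v_E\rangle-\operatorname{ord}_EV_0\big)+\tfrac1n\operatorname{ord}_Eu .$$
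Effectivity on the divisors of $T$ gives $u\in\mathbb K[M]$. Effectivity on the $E_v$ gives
$$\langle m,v\rangle\ge n(1-c\mu)\qquad\text{for all } m\in\operatorname{supp}u,\ v\in S.$$
Summing over $v\in S$ shows that $c\ge1/\mu$. If $c=1/\mu$, the numbers $\langle m,v\rangle$ for $v\in S$ are nonnegative with sum zero. They all vanish, so $m=0$. Then $u$ is constant and $D=D_V$. ∎

### Proof of Theorem 2.1

**(a)** Let $V\subset\mathbb K(Z)$ be spanned by $1$ and the $\Gamma$-orbit of a nonconstant function. Let $Z^\circ$ be a dense open set on which all elements of $V$ are regular. Then $\operatorname{ord}_EV=0$ for every prime divisor $E$ of $\pi^{-1}(Z^\circ)$. Write $D_V$ as in (4.1). The form $u\,\omega^{\otimes n}$ has order $nD_V(E)\ge0$ along each such $E$, so it is regular.

**(b)** Let $T'$ be the second torus and $\omega'$ its invariant form. Use the birational map to identify $\mathbb K(T')$ with $\mathbb K(T)$. Choose any invariant system $V$.

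The characterization of $D_V$ does not involve the torus. So Proposition 4.1 describes the same zero set $\mathcal Z$ of $D_V$ in two ways. On $\mathcal Z$, the form $\omega$ has order $0$ along the divisors of $T$ and order $-1$ elsewhere. The same holds for $\omega'$ and $T'$.

Put $u=\omega/\omega'$. It follows that $u\in\mathbb K[M]$ and that $\operatorname{ord}_{E_v}u\ge-1$ for $v\in S$. Also $\gamma u=\pm u$ for all $\gamma\in\Gamma$. So $\operatorname{supp}u$ is $W$-stable and lies in one coset of $M_\Delta$.

Suppose that $\operatorname{supp}u$ contains two distinct points, with difference $m\in M_\Delta$. Fix $v\in S$. On the Newton polytope of $u$ we have $v\ge-1$, and hence $v\le\kappa-1$ by (2.1). Therefore $|\langle gm,v\rangle|\le\kappa$ for all $g\in W$. This contradicts $\sigma>2\kappa$.

So $\operatorname{supp}u$ is a single $W$-fixed point, and $u$ is constant. Hence $T$ and $T'$ have the same prime divisors. Both are normal and affine, so their coordinate rings coincide.

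**(c)** Take $K_Y=\operatorname{div}_Y\omega$, which is a $\Gamma$-invariant divisor. Choose $n$ such that $-nK_Y$ is very ample, and put $V=H^0(Y,-nK_Y)\subset\mathbb K(T)$. The adjoint divisor
$$E\mapsto\operatorname{ord}_E\omega-\tfrac1n\operatorname{ord}_EV$$
is the discrepancy function of $Y$. Since $Y$ is terminal, it is effective and vanishes exactly on the prime divisors of $Y$.

An effective adjoint divisor of slope $c$ gives an effective $\mathbb Q$-divisor on $Y$ in the class $(1-cn)K_Y$. This forces $c\ge1/n$. So the discrepancy function is $D_V$.

By Proposition 4.1, the prime divisors of $Y$ are those of $T$ together with the $E_v$ for $v\in S$. Hence $K_Y=-\sum_{v\in S}E_v$. For every $j\geq0$, the space $H^0(Y,-jK_Y)$ is therefore spanned by the monomials $x^m$ with $\langle m,v\rangle\ge-j$ for all $v\in S$. Taking Proj of the anticanonical ring identifies $Y$ with the toric variety of the polytope $\{m:\langle m,v\rangle\ge-1\text{ for all }v\in S\}$. ∎

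### Proof of Theorem C

Take $\Gamma=G$ and $\Delta=G\cap T$. Let $m\in M_\Delta$ and $v\in N$ attain the minimum defining $\sigma$. By irreducibility there are $g_i,g_j'\in W$ such that $g_1m,\dots,g_dm$ is a basis of $M_{\mathbb Q}$ and $g'_1v,\dots,g'_dv$ is a basis of $N_{\mathbb Q}$.

The matrix $(\langle g_im,g_j'v\rangle)$ has entries of absolute value at most $\sigma$. Its determinant is a nonzero multiple of $[M:M_\Delta]=|\Delta|$. Hadamard's inequality gives $|\Delta|\le(\sigma\sqrt d)^d$. Hence $\sigma>2(d+1)\ge2\kappa$, and the action is sparse.

The general fibre of a Mori fibre space is uniruled. So Theorem 2.1(a), applied to a resolution, shows that the base is a point. The remaining claims follow from parts (c) and (b). ∎

## 5. Sparse stably free lattices

Let $d=2^r$ with $r\ge22$, and let
$$W=\mathsf Q_{2d}=\langle \zeta,j\mid \zeta^d=1,\ j^2=\zeta^{d/2},\ j\zeta j^{-1}=\zeta^{-1}\rangle .$$
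The element $z=j^2$ is the only involution in $W$. Put
$$\Lambda=\mathbb Z[W]/(1+z)=\mathbb Z[\zeta]\oplus\mathbb Z[\zeta]j,$$
where $\zeta$ becomes a primitive $d$-th root of unity. The $d$ elements $\zeta^i$ and $\zeta^ij$ with $0\le i<d/2$ form a $\mathbb Z$-basis $\mathcal B$ of $\Lambda$. The group $W$ permutes $\mathcal B$ up to sign.

A left $\Lambda$-lattice $M$ is the same thing as a $W$-lattice on which $z$ acts as $-1$. Write $\sigma(M)$ for the invariant of Section 2 with $\Delta=1$. For example, $\sigma(\Lambda)=1$.

**Proposition 5.1.** *There are at least $d^{d/4}$ pairwise non-isomorphic left $\Lambda$-lattices $M$ of $\mathbb Z$-rank $d$ with*
$$M\oplus\Lambda\cong M\oplus M\cong\Lambda\oplus\Lambda\qquad\text{and}\qquad\sigma(M)\ge5.$$

### 5.1. Arithmetic background

Let $F=\mathbb Q(\zeta+\zeta^{-1})$, with ring of integers $R=\mathbb Z[\zeta+\zeta^{-1}]$. In this section $n=[F:\mathbb Q]=d/4$. The discriminant of $F$ is $d_F=\frac12(d/2)^n$.

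By Weber's theorem, the narrow class number of $F$ is odd. Indeed, $\mathbb Q(\zeta)/F$ is ramified above $2$, so this number divides the class number of $\mathbb Q(\zeta)$, which is odd [Wa, Theorem 10.4]. In particular, the narrow class number equals the class number $h_F$.

The ring $\Lambda$ is an $R$-order in the totally definite quaternion algebra $B=\Lambda\otimes\mathbb Q=(-1,-1)_F$. This algebra ramifies at all $n$ real places and splits at all odd primes. Since $n$ is even and $F$ has only one prime above $2$, it splits at that prime too. We write $\operatorname{nrd}$ for the reduced norm and $\alpha\mapsto\bar\alpha$ for conjugation.

Fix a maximal order $\mathcal O\supset\Lambda$. An *ideal* is a full $R$-lattice $I\subset B$ that is a left $\mathcal O$-module. It is *integral* if $I\subset\mathcal O$. Every ideal is locally principal and satisfies $I\bar I=\operatorname{nrd}(I)\mathcal O$. The *class* of $I$ consists of the ideals $I\beta$ with $\beta\in B^\times$. Write $\|I\|$ for the absolute norm of the fractional $R$-ideal $\operatorname{nrd}(I)$.

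We use four standard results. For the first three see [Vt].

**(Q1) Eichler's mass formula** [Vt, Main Theorem 26.1.5]. If $\mathcal O_I$ denotes the right order of $I$, then
$$\sum_{\text{classes }[I]}\frac1{[\mathcal O_I^\times:R^\times]}=\frac{2\,\zeta_F(2)\,d_F^{3/2}\,h_F}{(2\pi)^{2n}} .$$

**(Q2) The zeta function of $\mathcal O$.** For $s>2$,
$$\sum_{I\subset\mathcal O}\|I\|^{-s}=\zeta_F(s)\,\zeta_F(s-1).$$

**(Q3) The Hasse–Schilling norm theorem.** Every totally positive element of $F$ is a reduced norm from $B$.

**(Q4) Strong approximation** [PR, Theorem 7.12]. Let $\mathrm{SL}_2(B)$ be the group of matrices of reduced norm $1$ in $\mathrm M_2(B)$. As an algebraic group over $F$, it is simply connected, absolutely almost simple, and noncompact at the real places. Hence its $F$-points are dense in its finite adelic points.

Call a class *special* if $\operatorname{nrd}(I)$ has a totally positive generator. This does not depend on the representative $I$.

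### 5.2. Special classes give stably free lattices

By (Q3), each special class contains an ideal $I$ with $\operatorname{nrd}(I)=R$. Fix one. At each prime $\mathfrak q$ write $I_{\mathfrak q}=\mathcal O_{\mathfrak q}a_{\mathfrak q}$, with $a_{\mathfrak q}=1$ for almost all $\mathfrak q$. Since $\mathcal O_{\mathfrak q}\cong \mathrm M_2(R_{\mathfrak q})$, we may multiply $a_{\mathfrak q}$ on the left by a unit so that $\operatorname{nrd}(a_{\mathfrak q})=1$.

Let $M_I\subset B$ be the $R$-lattice with completions $\Lambda_{\mathfrak q}a_{\mathfrak q}$. It is a left $\Lambda$-lattice of $\mathbb Z$-rank $d$, and $\mathcal OM_I=I$. A homomorphism between full left $\Lambda$-lattices in $B$ is right multiplication by an element of $B$. So distinct classes give non-isomorphic lattices.

**Lemma 5.2.** $M_I\oplus\Lambda\cong M_I\oplus M_I\cong\Lambda^2$.

*Proof.* Put $\hat a=(a_{\mathfrak q})$ and $\widehat\Lambda=\prod_{\mathfrak q}\Lambda_{\mathfrak q}$. The adelic matrix $\operatorname{diag}(\hat a,1)$ has reduced norm $1$, and $\mathrm{GL}_2(\widehat\Lambda)$ is open. By (Q4), we can write
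$$\operatorname{diag}(\hat a,1)=\hat u\gamma,\qquad \hat u\in\mathrm{GL}_2(\widehat\Lambda),\quad \gamma\in\mathrm{SL}_2(B).$$
The lattices of row vectors $M_I\oplus\Lambda$ and $\Lambda^2\gamma$ then have the same completions, so they are equal. The same argument applies to $\operatorname{diag}(\hat a,\hat a)$. ∎

### 5.3. Small $\sigma$ forces an ideal of small norm

**Lemma 5.3.** *If $\sigma(M_I)\le4$, then the class of $I$ contains an integral ideal $J$ with $\|J\|\le(16d)^{n/2}$.*

*Proof.* Put $M=M_I$. Choose nonzero $m\in M$ and $v\in\operatorname{Hom}(M,\mathbb Z)$ with $|\langle gm,v\rangle|\le4$ for all $g\in W$. Define
$$\psi\colon M\to\Lambda,\qquad\psi(y)=\sum_{g\in\mathcal B}\langle g^{-1}y,v\rangle\,g .$$
Each summand is unchanged when $g$ is replaced by $zg$. So the sum may be taken over $W/\langle z\rangle$, and $\psi$ is $\Lambda$-linear. It is nonzero, so $\psi(y)=y\beta$ for some $\beta\in B^\times$.

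The class of $I$ contains the two integral ideals
$$I\beta=\mathcal O\psi(M)\subset\mathcal O,\qquad I\bar m\subset I\bar I=\mathcal O .$$
Put $\alpha=m\beta=\psi(m)$. Since $\operatorname{nrd}(I)=R$,
$$\|I\beta\|\cdot\|I\bar m\|=\mathrm N_{F/\mathbb Q}(\operatorname{nrd}\alpha).$$

The coordinates $\alpha_g$ of $\alpha$ in the basis $\mathcal B$ have absolute value at most $4$. Write $\alpha=\xi+\xi'j$ with $\xi,\xi'\in\mathbb Z[\zeta]$, so that $\operatorname{nrd}\alpha=\xi\bar\xi+\xi'\bar\xi'$. The trace of $\zeta^i$ from $\mathbb Q(\zeta)$ to $\mathbb Q$ vanishes for $0<|i|<d/2$. Therefore
$$\frac1n\operatorname{Tr}_{F/\mathbb Q}(\operatorname{nrd}\alpha)=\sum_{g\in\mathcal B}\alpha_g^2\le16d .$$
The element $\operatorname{nrd}\alpha$ is totally positive. The inequality of arithmetic and geometric means gives $\mathrm N_{F/\mathbb Q}(\operatorname{nrd}\alpha)\le(16d)^n$. So one of the two ideals has the required norm. ∎

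### 5.4. Proof of Proposition 5.1

We show that special classes outnumber integral ideals of small norm.

*The number $H$ of special classes.* Multiplication by a fractional ideal $\mathfrak a$ of $R$ permutes the classes, preserves right orders, and multiplies reduced norms by $\mathfrak a^2$. The narrow class group has odd order $h_F$, so each of its elements is a square. Hence the fibres of $\operatorname{nrd}$ over this group all have the same mass.

Each class contributes at most $1$ to the mass, and $\zeta_F(2)>1$. So (Q1) gives
$$H\ge\frac{2d_F^{3/2}}{(2\pi)^{2n}}=\frac1{\sqrt2}\left(\frac{d^{3/2}}{8\sqrt2\,\pi^2}\right)^n\ge\left(\frac{d^{3/2}}{112}\right)^n.\tag{5.1}$$
The last step uses $8\sqrt2\,\pi^2<111.7$ and $n\ge2^{20}$.

*The number $H'$ of integral ideals with $\|J\|\le(16d)^{n/2}$.* The field $F$ has one prime of norm $2$. Every other prime has norm $id\pm1\ge id/2$ for some $i\ge1$. At most $n$ primes have any given norm. Since $-\log(1-t)\le2t$ for $0\le t\le\frac12$, we get, for $s>1$,
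$$\log\zeta_F(s)\le1+4n\sum_{i\ge1}(id/2)^{-s}\le1+2\sum_{i\ge1}i^{-s}\le3+\frac2{s-1}.$$
Thus $\zeta_F(2.01)\le\zeta_F(1.01)\le e^{203}$. Applying (Q2) with $s=2.01$ gives
$$H'\le e^{406}\,(16d)^{1.005\,n}.\tag{5.2}$$

*Comparison.* The function $d^{3/2}/\big(112\,(16d)^{1.005}\big)$ increases with $d$. At $d=2^{22}$ it equals $\frac87\cdot2^{-0.13}>1.04$. By (5.1) and (5.2),
$$H/H'\ge e^{-406}\,(1.04)^{2^{20}}>2 .$$

By Lemma 5.3, more than $H/2$ special classes have $\sigma(M_I)\ge5$. Since $\sqrt d\ge2048$, inequality (5.1) gives $H/2\ge d^n=d^{d/4}$. Lemma 5.2 completes the proof. ∎

## 6. Proof of Theorem A

Identify $\operatorname{Gal}(L/k)$ with $W$. For a $W$-lattice $M$, let $T_M$ be the $k$-torus split by $L$ with character lattice $M$. Take $M$ as in Proposition 5.1, and put $T=T_M$.

**(1)** The lattice $\Lambda$ is induced from the sign representation of $\langle z\rangle$. So $T_\Lambda$ is the Weil restriction, from $L^z$ to $k$, of the norm-one torus of the quadratic extension $L/L^z$. This norm-one torus is an open subset of a smooth conic with a rational point. Hence $T_\Lambda$ is $k$-rational of dimension $d$. Proposition 5.1 gives
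$$T\times T_\Lambda\cong T\times T\cong T_\Lambda\times T_\Lambda,$$
which proves (1).

**(2)** The element $z$ acts on $M$ as $-1$, and $\sigma(M)\ge5$. So the action of $\Gamma=\operatorname{Aut}(\bar k/k)$ on $T_{\bar k}$ is sparse.

Suppose that $T$ is $k$-birational to $Z\times\mathbb P^1$. Then $Z$ is geometrically integral of dimension $d-1>0$, and we may assume that it is smooth. The subfield $\bar k(Z)$ is $\Gamma$-stable. By Theorem 2.1(a), $Z^\circ\times\mathbb P^1$ carries a nonzero regular pluricanonical form for some dense open $Z^\circ\subset Z_{\bar k}$. This is impossible, because the canonical bundle has degree $-2$ on every fibre $\mathbb P^1$. Taking $Z=\mathbb P^{d-1}$ shows that $T$ is not $k$-rational.

**(3)** Let $M'$ be any lattice as in Proposition 5.1. By Theorem 2.1(b), a $k$-birational map $T_M\dashrightarrow T_{M'}$ is an isomorphism of varieties over $\bar k$, and hence over $k$. After a translation it preserves the identity element. It is then a group isomorphism, because the units of $\bar k[M]$ are scalar multiples of characters.

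Taking $M'=M$ proves (3). In general we get $M\cong M'$. So the $d^{d/4}$ lattices of Proposition 5.1 give pairwise non-birational tori. ∎

## 7. Proof of Theorem B

Take $M$ as in Proposition 5.1. Let $W$ act on $T=\operatorname{Spec}\mathbb C[M]$ by $g(x^m)=x^{gm}$. The action is sparse. It is faithful, because every nontrivial subgroup of $W$ contains $z$. We will take for $X$ a birational model of $T/W$.

**Step 1: stable rationality.** The group $W$ permutes the standard coordinates $x_i$ of $\operatorname{Spec}\mathbb C[\Lambda]$ up to inversion. So it permutes the functions $(1-x_i)/(1+x_i)$ up to sign. Hence this torus is equivariantly birational to the linear representation $U=\Lambda\otimes\mathbb C$. Since $M\oplus\Lambda\cong\Lambda^2$, the quotients $(T\times U)/W$ and $(U\times U)/W$ are birational.

The no-name lemma says that $(Y\times U')/W$ is birational to $(Y/W)\times\mathbb A^{\dim U'}$ whenever $W$ acts faithfully on a variety $Y$ and $U'$ is a linear representation. The representation $U$ has a faithful two-dimensional summand $U_0$. Therefore $(T/W)\times\mathbb A^d$ is birational to $(U_0/W)\times\mathbb A^{2d-2}$. The surface $U_0/W$ is rational by Castelnuovo's theorem.

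**Step 2: ramified divisors.** Let $E$ be a divisor over $T$ whose inertia group in $W$ has order $\rho>1$. We claim that
$$A(E)\ge\rho d/2.\tag{7.1}$$

The inertia group is cyclic and acts trivially on $\mathbb C(E)$. A generator $g$ multiplies a uniformizer, to first order, by a primitive $\rho$-th root of unity $\varepsilon$.

The inertia group contains $z$. Hence $v_E=-v_E$, so $v_E=0$ and $E$ has a centre on $T$. This centre is fixed pointwise by $z$, so it is a $2$-torsion point. It is also fixed by $g$.

Choose local coordinates $y_1,\dots,y_d$ at this point with $gy_i=\varepsilon^{a_i}y_i$ and $0\le a_i<\rho$. The numbers $\varepsilon^{a_i}$ are the eigenvalues of $g$ on $M\otimes\mathbb C$. None equals $1$, since a power of $g$ acts as $-1$. Their multiset is stable under complex conjugation. Hence $\sum a_i=\rho d/2$.

Comparing leading terms along $E$ gives $\operatorname{ord}_Ey_i\equiv a_i\pmod\rho$. So $\operatorname{ord}_Ey_i\ge a_i$. Finally, $\omega$ is a unit times
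$$y_1\cdots y_d\ \frac{dy_1}{y_1}\wedge\dots\wedge\frac{dy_d}{y_d}.$$
Thus $A(E)\ge\sum\operatorname{ord}_Ey_i\geq\rho d/2$, which proves (7.1).

**Step 3: no uniruled fibrations.** Let $Y$ be a smooth projective model of $T/W$. Let $\pi\colon Y\to Z$ be a dominant morphism with $\dim Z>0$. Choose a nonconstant function $\varphi$ that is regular on a dense open set $Z^\circ\subset Z$. Apply Proposition 4.1 to $V=\langle1,\varphi\rangle\subset\mathbb C(T)$, and write $D_V$ as in (4.1).

The form
$$\eta=\prod_{g\in W}g(u\,\omega^{\otimes n})$$
is $W$-invariant. So it is a rational pluricanonical form on $Y$, of weight $s=n|W|$.

Let $\bar E$ be a prime divisor of $\pi^{-1}(Z^\circ)$. Let $E$ be a divisor over $T$ lying above it, with ramification index $\rho$. Every $W$-conjugate $E'$ of $E$ has $\operatorname{ord}_{E'}V=0$ and $A(E')=A(E)$. Hence $\frac1s\operatorname{ord}_E\eta$ is the average of $D_V$ over these conjugates. Proposition 4.1 and the Hurwitz formula give
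$$\rho\Big(1+\frac{\operatorname{ord}_{\bar E}\eta}s\Big)=1+\frac{\operatorname{ord}_E\eta}s\ge\max\Big(1,\frac{A(E)}2\Big)\ge\rho .$$
The last inequality is trivial if $\rho=1$, and it follows from (7.1) otherwise.

So $\operatorname{ord}_{\bar E}\eta\ge0$, and $\eta$ is regular on $\pi^{-1}(Z^\circ)$. It induces a nonzero pluricanonical form on each component of a general fibre of $\pi$. These components are therefore not uniruled.

**Step 4: the Fano model.** The variety $T/W$ is unirational. By [BCHM, Corollary 1.3.3], it is birational to a $\mathbb Q$-factorial terminal Mori fibre space $X\to Z$. By Step 3, $Z$ is a point. So $X$ is a Fano variety of Picard rank one, and Steps 1 and 3 give the stated properties. ∎
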